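\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{dfn}{Definition}[section]
\newtheorem{thm}[dfn]{Theorem}
\newtheorem{lem}[dfn]{Lemma}
\newtheorem{ex}[dfn]{Example}
\newtheorem{prop}[dfn]{Proposition}
\numberwithin{equation}{section}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\ext}{\mathrm{ext}}
\newcommand{\hcat}{h_{\mathrm{cat}}}
\newcommand{\hgt}{\mathrm{ht}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Stab}{\mathrm{Stab}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}
\title[ON PSEUDO-ANOSOV AUTOEQUIVALENCES OF K3 SURFACES]{ON ENTROPY AND PSEUDO-ANOSOV AUTOEQUIVALENCES OF GENERIC K3 SURFACES}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove a Nielsen--Thurston theorem for the derived category of a K3 surface of Picard number one. For any autoequivalence $\Phi$, either some nonzero object has a bounded orbit, or $\dim\Hom^*(E,\Phi^nF)$ is comparable to $e^{n\hcat(\Phi)}$ for all nonzero objects $E$ and $F$. We determine which case occurs. There are only finitely many conjugacy classes, modulo shifts, with positive entropy below a given bound. Under a condition on one angle, we obtain Thurston's asymptotic formula with an exponentially smaller error term. The main tool is a lower bound for Ext groups of spherical objects by the product of their masses.
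\end{abstract}
\maketitle

\section{Introduction}
\subsection{Motivation and Results}
Dimitrov, Haiden, Katzarkov and Kontsevich \cite{DHKK} attached to an autoequivalence $\Phi$ of $D^b(X)$ its categorical entropy $h_t(\Phi)$. The value $\hcat=h_0$ is the exponential growth rate of $\delta'(G,\Phi^nG)$, where $G$ is a split generator and
\[\delta'(E,F):=\sum_{k\in\ZZ}\dim\Ext^k(E,F).\]
Kikuta and Takahashi \cite{KT} conjectured that it is computed on the numerical Grothendieck group, as in the Gromov--Yomdin theorem. Ouchi \cite{Ouc} confirmed this for spherical twists, but found the counterexample $T_{\OO_X}\circ(-\otimes\OO_X(-1))$ on every K3 surface. So the Mukai lattice does not control the dynamics of autoequivalences, and one would like to know what does.

For mapping classes of a closed surface of genus at least two, homology fails in the same way. Its place is taken by the geometric intersection number $i$.

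\begin{thm}[\cite{Th}, \cite{FM}]\label{thurston}
Let $f$ be a mapping class, no positive power of which fixes an essential simple closed curve. Then there is $\lambda>1$ such that
\[\lim_{n\to\infty}\lambda^{-n}i(\alpha,f^n\beta)=I^-(\alpha)I^+(\beta)>0\]
for all such curves $\alpha,\beta$, where $I^\pm$ are the intersection numbers with two measured foliations. Only finitely many conjugacy classes have $\lambda$ below a given bound.
\end{thm}

Fan, Filip, Haiden, Katzarkov and Liu proposed a categorical counterpart in terms of the mass $m_\sigma$ of a Bridgeland stability condition $\sigma$.

\begin{dfn}[\cite{FFHKL}]
An autoequivalence $\Phi$ is pseudo-Anosov if the growth rate $\limsup_n\frac1n\log m_\sigma(\Phi^nF)$ is the same positive number for all $F\neq0$.
\end{dfn}

They verified a weak form of this property for Ouchi's functor on the quintic threefold, and left open whether an autoequivalence has finitely many growth rates. For K3 surfaces of Picard number one, Fan and Lai \cite{FL} divided autoequivalences into types by their action on the Mukai lattice, and Wang \cite{Wang} completed the description of these types by entropy. Those types belong to cosets of the derived Torelli group, and their pseudo-Anosov type is a different notion. We treat the individual autoequivalences.

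Let $X$ be a complex projective K3 surface of Picard number one. By Bayer and Bridgeland \cite{BB}, the space $Y^\circ:=\Stab^\dagger(X)/\widetilde{\mathrm{GL}}{}_2^+(\RR)$ is the universal cover of the hyperbolic plane minus a discrete set. Its metric completion $Y$ is a CAT$(-1)$ space. It has one cone point of infinite angle for each spherical object up to shift. An autoequivalence has positive entropy exactly when it translates along a geodesic of $Y$, called its axis (Proposition \ref{growthG}). We say that the axis is \emph{bent} if its angle at some cone point is not a multiple of $\pi$.

\begin{thm}\label{A}
Let $\Phi\in\Aut(D^b(X))$ and $\lambda:=e^{\hcat(\Phi)}$. The following are equivalent.
\begin{itemize}
\item[(1)] $\Phi$ is pseudo-Anosov.
\item[(2)] There is no $F\neq0$ such that $m_\sigma(\Phi^nF)$ is bounded for $n\geq0$.
\item[(3)] $\Phi$ has a bent axis.
\item[(4)] We have $\lambda>1$, and for all nonzero $E,F\in D^b(X)$ there is $C>0$ with
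\[C^{-1}\lambda^n\leq\delta'(E,\Phi^nF)\leq C\lambda^n\qquad(n\gg0).\]
\end{itemize}
\end{thm}

In particular, Ouchi's counterexample is pseudo-Anosov (Example \ref{exO}). The next theorem concerns all autoequivalences of positive entropy.

\begin{thm}\label{B}
\begin{itemize}
\item[(1)] If $\lambda=e^{\hcat(\Phi)}>1$, then for every object $F$ the sequence $m_\sigma(\Phi^nF)$ is either bounded or comparable to $\lambda^n$.
\item[(2)] For each $B>0$, the group $\Aut(D^b(X))/\ZZ[1]$ has only finitely many conjugacy classes with $0<\hcat\leq B$. In particular, the set of entropies is closed and discrete.
\end{itemize}
\end{thm}

When one angle of the axis is large, we obtain the limit formula of Theorem \ref{thurston}.

\begin{thm}\label{C}
Let $\Phi$ be pseudo-Anosov, and assume that its axis has an angle greater than $2\pi$. Then there are $\mu<\lambda$ and functions $I^\pm$, positive on nonzero objects, such that
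\[\delta'(E,\Phi^nF)=I^-(E)I^+(F)\lambda^n+O(\mu^n)\]
for all $E,F\in D^b(X)$.
\end{thm}

We do not know whether the assumption on the angle can be removed, or whether $\lambda$ is always algebraic. These results come from the following inequality and the argument which proves it. Here $m_p$ is the mass of a normalized stability condition over $p$.

\begin{thm}\label{D}
Let $S,S'$ be spherical objects, and let $p\in Y^\circ$ lie on the geodesic between their cone points. Then
\[\delta'(S,S')\geq\tfrac12\,m_p(S)\,m_p(S').\]
\end{thm}

To prove it, we add the Mukai vectors of the cohomology objects of $S$ \emph{without signs}. The sum has negative square, so it lies in one of two opposite cones. We show that the position of $S$ in $Y$ decides which one. If $S$ and $S'$ give opposite cones, the pairing of the two sums is large, and it is a lower bound for $\delta'(S,S')$.

Several ingredients are known. The spectral sequence argument of Section \ref{coh} goes back to Mukai, and was applied to spherical objects by Ishii and Uehara \cite{IU}. The hyperbolic metric on $Y^\circ$ was studied by Kawatani \cite{Kaw}. Barbacovi and Kikuta \cite{BK} used $\delta'$ as an intersection number. Fan, Lee and Li \cite{FLL} study convexity of masses on the metric completion, and have announced it in all Picard numbers. We prove the case we need (Proposition \ref{convex}) without claiming the statement as new.

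\subsection{Notation and Convention}
The surface $X$ is as above, with ample generator $\OO_X(1)$. We put $\Gamma:=\Aut(D^b(X))/\ZZ[1]$, $\ext^k:=\dim\Ext^k$ and
\[\delta'_t(E,F):=\sum_k\ext^k(E,F)e^{-kt}.\]
The function $\delta'=\delta'_0$ is symmetric by Serre duality. We write $f\asymp g$ if $f/g$ lies between two positive constants. The letter $C$ denotes positive constants, which may change from line to line.

\section{Preliminaries}
\subsection{Categorical entropy}
We fix the split generator $G:=\OO_X(1)\oplus\OO_X(2)\oplus\OO_X(3)$. By \cite[Section 2]{DHKK}, the complexity $\delta_t(G,F)$ is comparable to $\delta'_t(G,F)$, uniformly in $F$. Hence $h_t(\Phi)=\lim\frac1n\log\delta'_t(G,\Phi^nG)$, and
\begin{equation}\label{sub}
\delta'_t(E,F)\leq C\,\delta'_t(E,G)\,\delta'_t(G,F).
\end{equation}
For a stability condition $\sigma=(Z,\mathcal P)$, the \emph{stable factors} of $F$ are the Jordan--H\"older factors of its Harder--Narasimhan factors. We put $m_{\sigma,t}(F):=\sum_A|Z(A)|e^{t\phi(A)}$, summing over the stable factors $A$, and $m_\sigma:=m_{\sigma,0}$. By Ikeda \cite{Ike}, we have
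\begin{equation}\label{ikeda}
m_{\sigma,t}(F)\leq m_{\sigma,t}(G)\,\delta_t(G,F)\leq C\,\delta'_t(G,F).
\end{equation}

\subsection{Mukai lattices and stability conditions}
Let $N$ be the algebraic Mukai lattice. It has signature $(2,1)$, and $\chi(E,F)=-\la v(E),v(F)\ra$. Let $\HH$ be one sheet of $\{p\in N_\RR\mid p^2=-1\}$. It is a hyperbolic plane with tangent spaces $p^\perp$. We call a vector \emph{future} (resp.\ \emph{past}) if it is a positive (resp.\ negative) multiple of a point of $\HH$. If $x$ is future and $y$ is past, then
\begin{equation}\label{CS}
\la x,y\ra\geq\sqrt{x^2y^2}>0.
\end{equation}
A \emph{root} is a vector $s\in N$ with $s^2=-2$. Let $\HH^\circ$ be the complement in $\HH$ of the points $s/\sqrt2$, where $s$ runs over the future roots. We use the following known results.

\begin{thm}\label{known}
\begin{itemize}
\item[(1)] {\rm(\cite{Bri}, \cite{BB})} The central charge induces a universal covering $Y^\circ\to\HH^\circ$. The group $\Gamma$ acts on $Y^\circ$ with finite stabilizers. It induces all deck transformations, and it acts on $\HH$ through a Fuchsian group of finite covolume.
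\item[(2)] {\rm(\cite[Corollary 6.9]{BB}, \cite[Proposition 2.9]{HMS})} A spherical object is stable for some $\sigma\in\Stab^\dagger(X)$. For every $\sigma$, its stable factors are spherical.
\item[(3)] {\rm(\cite[Theorem 2.15]{BM}, \cite{MYY})} Let $a=ka_0$ with $k>0$, $a_0$ primitive and $a_0^2\geq-2$, and let $\sigma$ be generic. The stack of $\sigma$-semistable objects of class $a$ and fixed phase is nonempty, of dimension $a^2+\epsilon(a)$. Here $\epsilon(a)=1,k,k^2$ for $a^2>0$, $a^2=0$, $a^2<0$ respectively. There are no semistable objects if $a_0^2<-2$.
\end{itemize}
\end{thm}

We call $\sigma$ \emph{normalized} if $Z=\la e+\sqrt{-1}\,n,-\ra$ with $e,n$ orthonormal. Then $e,n$ span the tangent plane at the corresponding point $p\in Y^\circ$. In pairings, we identify $p$ with its image in $\HH$. The \emph{frame} $(p,n)$ determines $\sigma$ up to an even shift, and rotating $n$ adds a constant to all phases. We have
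\begin{equation}\label{Z}
|Z_p(x)|^2=x^2+\la x,p\ra^2.
\end{equation}
Thus $m_p:=m_\sigma$ depends only on $p$, and $m_{\Phi p}(\Phi F)=m_p(F)$.

\begin{lem}\label{walls}
Let $F\in D^b(X)$.
\begin{itemize}
\item[(1)] If $m_p(F)$ is bounded on a set $U\subset Y^\circ$ with bounded image in $\HH$, then the classes of the stable factors of $F$ on $U$ form a finite set $\Sigma$.
\item[(2)] For $p$ close to $p_0$, the stable factors of $F$ at $p$ are semistable at $p_0$, and their Jordan--H\"older factors are the stable factors of $F$ at $p_0$.
\item[(3)] The gradient of $\log|Z_p(x)|$ has length at most $1$ if $x^2\geq0$, and at most $\coth d(p,x/\sqrt2)$ if $x$ is a future root.
\end{itemize}
\end{lem}
\begin{proof}
A stable class satisfies $x^2\geq-2$, and $2|Z_p(x)|^2-x^2$ is a positive definite form. This gives (1). It also shows that only finitely many phases modulo $\ZZ$ occur at $p_0$ below a given mass. So (2) follows from the continuity of the slicing (cf.\ \cite[Section 9]{Bri}). For (3), differentiate \eqref{Z}.
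\end{proof}

We call the geodesics $\HH\cap(\RR x+\RR y)$, for independent $x,y\in\Sigma$, the \emph{walls} of $F$. By (2), the stable factors are locally constant off the walls. Along a geodesic, they change only where it crosses a wall transversally. By (3), the functions $m_p$ are uniformly comparable for $p$ in a compact subset of $Y^\circ$.

\subsection{The metric completion}
The completion $Y$ adds a \emph{cone point} $c$ for each component of the preimage of a small punctured disc around a point $s/\sqrt2$. Near $c$ we have polar coordinates $(r,\theta)$ with $\theta\in\RR$. The space $Y$ is complete, simply connected and locally CAT$(-1)$, so it is CAT$(-1)$ \cite[II.4]{BH}. Its geodesics consist of hyperbolic segments which meet at cone points with angles $|\theta-\theta'|\geq\pi$.

Put $\ell(\Phi):=\inf_yd(y,\Phi y)$. If $\ell(\Phi)>0$, we call $\Phi$ \emph{hyperbolic}. It then translates along a unique geodesic, its \emph{axis}.

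\begin{lem}\label{thick}
There are a compact set $K\subset Y^\circ$ and $\ell_0>0$ with the following properties. Every axis meets $\Gamma K$. If $\ell(\Phi)<\ell_0$, then $\Phi$ fixes a point of $Y$ or preserves a horoball at a cusp, and so $\ell(\Phi)=0$.
\end{lem}
\begin{proof}
A root is not orthogonal to a nonzero isotropic vector of $N$. So deep horoballs at the cusps lie in $\HH^\circ$, and there are finitely many orbits of cone points. Remove from $Y$ an invariant, uniformly separated family of such horoballs and of small balls around the cone points. What remains is $\Gamma K$ with $K$ compact. No removed set contains a complete geodesic. If $\Phi$ moves a point of a removed set sufficiently little, it preserves that set. If it moves a point of $\Gamma K$ sufficiently little, it has a fixed point, by proper discontinuity.
\end{proof}

\section{Cohomology objects and Ext groups}\label{coh}
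In this section, we bound $\delta'$ from below by a Mukai pairing. Fix a frame $(p,n)$, and let $H^i$ denote cohomology for the heart $\mathcal P((0,1])$. We put
\[R(F):=\bigoplus_iH^i(F),\qquad w(F):=v(R(F)),\qquad \hgt(F):=\la w(F),n\ra=\sum_x|\la x,n\ra|.\]
Here and below, $x$ runs over the classes of the stable factors of $F$, with multiplicities. The frame is \emph{regular} for $F$ if no stable factor has integer phase. In this case $w(F)=\sum\operatorname{sgn}\la x,n\ra\,x$, and the truncations $F_{>k}$ for $k\in\ZZ$ are constant near the frame.

\begin{lem}\label{ss}
For all objects $E,F$, we have
\begin{equation}\label{ext1}
\ext^{q+1}(E,F)\geq\sum_i\ext^1(H^iE,H^{i+q}F),\qquad\delta'(E,F)\geq\la w(E),w(F)\ra.
\end{equation}
If $S$ is spherical, the classes of the nonzero $H^i(S)$ are all future or all past.
\end{lem}
\begin{proof}
There is a spectral sequence
\[E_2^{k,q}=\bigoplus_i\Ext^k(H^iE,H^{i+q}F)\Rightarrow\Ext^{k+q}(E,F).\]
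By Serre duality, only the columns $k=0,1,2$ occur. So the column $k=1$ survives. Since $\ext^1(A,B)\geq\la v(A),v(B)\ra$ in the heart, we get \eqref{ext1}.

Let $E=F=S$. Then $E_2^{1,q}=0$ for $q\neq\pm1$. The identity spans $\Hom(S,S)$ and is nonzero in $E_2^{0,0}$, so $E_2^{1,-1}=0$. Its Serre dual $E_2^{1,1}$ vanishes too. Hence the classes in question have negative squares and nonpositive pairings. Now use \eqref{CS}.
\end{proof}

Write $w(F)=\hgt(F)\,n+w^\perp(F)$. We call an object $F$ \emph{future} or \emph{past} if $w^\perp(F)$ is so. A spherical object is always one of the two, of the same kind as $w(S)$. At a regular frame, replacing $n$ by $-n$ exchanges future and past.

\begin{lem}\label{cone}
\begin{itemize}
\item[(1)] If one of $E,F$ is future and the other is past, then $\la w(E),w(F)\ra\geq\hgt(E)\hgt(F)$. If moreover $w(E)^2,w(F)^2<0$, then the pairing is at least $2\,\hgt(E)\hgt(F)$.
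\item[(2)] Let $E$ be future (resp.\ past). If $\hgt(F)^2>\delta'(F,F)$ and $\hgt(E)\hgt(F)>\delta'(E,F)$, then $F$ is future (resp.\ past).
\end{itemize}
\end{lem}
\begin{proof}
For (1), apply \eqref{CS} to the vectors $w^\perp$ and use $(w^\perp)^2=w^2-\hgt^2$. In (2), we have $w^\perp(F)^2<0$ by \eqref{ext1}. If $F$ were of the kind opposite to $E$, then (1) would contradict \eqref{ext1}.
\end{proof}

The next lemma lets us replace heights by masses.

\begin{lem}\label{avg}
For $0<\alpha\leq\pi$ there is $\eta(\alpha)>0$, with $\eta(\pi)=1/2$, such that the following holds. Let $g_1,\dots,g_k$ be nonzero finite sums of the form $g(n)=\sum a_x|\la x,n\ra|$ with $a_x>0$, and put $M(g):=\sum a_x|Z_p(x)|$. In every arc of unit tangent vectors at $p$ of length $\alpha$, the inequality
\[\prod_jg_j(n)/M(g_j)\geq\eta(\alpha)^k\]
holds on a set of positive measure. On this set, each factor is at least $\eta(\alpha)^k$.
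\end{lem}
\begin{proof}
Each $g_j/M(g_j)$ is a convex combination of translates of $|\cos|$, and so is at most $1$. Let $\log\eta(\alpha)$ be the least average of $\log|\cos|$ over an interval of length $\alpha$. By concavity of the logarithm, the average of $\log(g_j/M(g_j))$ is at least $\log\eta(\alpha)$. Sum over $j$.
\end{proof}

\section{Masses near cone points}\label{local}
In this section, we fix a cone point $c$ and study how cohomology objects change as we turn around it. Let $s$ be the future root under $c$, and let $e_\theta\in s^\perp$ be the unit vector of angle $\theta$.

Near $c$ we have $|Z(s)|=\sqrt2\sinh r$, while $|Z(x)|$ is bounded away from zero for all $x\neq0,\pm s$ with $x^2\geq-2$. So a semistable object of class $s$, which exists by Theorem \ref{known}, is stable on a whole punctured neighborhood of $c$. We denote it by $S=S_c$. Any stable object of class $\pm s$ there is a shift of $S$, since $\chi(S,S)>0$.

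Every spherical object arises in this way, up to shift. Indeed, start at a very general point where it is stable and move straight toward its root. A wall which destabilizes it passes through that root, so it does not meet the path.

Let $\sigma(r,\theta,\psi)$ be the normalized stability condition at $(r,\theta)$ whose vector $n$ is the parallel transport of $-e_\psi$ along the ray. We orient the angles and choose the even shift so that
\[\phi(S)=\frac12+\frac{\theta-\psi}{\pi}.\]
Increasing $\psi$ by $u$ lowers all phases by $u/\pi$.

We first record the mass--Hom bound. It is known in much greater generality \cite[Theorem 7.5]{LLL}, but has a short proof here.

\begin{lem}\label{MH}
Uniformly in $F$, we have $m_{\sigma,t}(F)\asymp\delta'_t(G,F)$ and $m_{\sigma,-t}(F)\asymp\delta'_t(F,G)$.
\end{lem}
\begin{proof}
We claim that $\delta'(S,F)\leq Cm_p(F)$. We may take $p=(r,\theta)$ with $r$ small and fixed, and $F$ stable and not a shift of $S$. Increase $\theta$ with $\psi$ fixed. Stable objects other than shifts of $S$ change phase at a rate $O(r)$, uniformly. So $\phi(F)-\phi(S)$ becomes an integer within an angle $2\pi$. If $F$ is still stable then, $\Hom^*(S,F)$ is concentrated in one degree, and $\delta'(S,F)=|\la s,v(F)\ra|\leq C|Z(F)|$. Whenever $F$ becomes strictly semistable, we continue with its Jordan--H\"older factors. Their total mass grows by a bounded factor by Lemma \ref{walls}(3), so the process ends and the claim follows.

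Apply the claim to the summands of $G$. For a stable object $A$, we have $\Ext^k(G,A)=0$ unless $|k+\phi(A)|\leq C$. Thus $\delta'_t(G,F)\leq Cm_{\sigma,t}(F)$. The rest follows from \eqref{ikeda} and Serre duality.
\end{proof}

Fix $F$, and let $\theta$ vary in a bounded interval. By Lemma \ref{walls}(3) for $x\neq\pm s$ and the formula for $|Z(s)|$, the mass of $F$ stays bounded as $r\to0$. Hence $F$ has finitely many walls there. For small $r$, only the walls through $c$ matter, and the stable factors depend only on $\theta$. We put
\[\hgt_\psi(F):=\sum_x|\la x,e_\psi\ra|,\qquad m_c(F):=\sum_x|Z_c(x)|,\]
with $|Z_c|$ given by \eqref{Z}. These numbers do not depend on $\theta$. Indeed, they take finitely many values and differ by $O(r)$ from the height and the mass, which are continuous in $\theta$.

We call $\psi$ \emph{generic} if $\la x,e_\psi\ra\neq0$ for all $x\in N\setminus\ZZ s$. This excludes countably many values. For generic $\psi$ and small $r$, the only stable factors which can have integer phase are shifts of $S$. Therefore the truncations $F_{>k}$ for $\sigma(r,\theta,\psi)$ are the same for all small $r$ and all
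\[\psi-\tfrac\pi2<\theta\leq\psi+\tfrac\pi2.\]
We denote them by $F^\psi_{>k}$, and define $R_\psi(F)$ and $w_\psi(F)$ from them. At $\theta=\psi+\pi/2$, the object $S$ is stable of phase $1$, so it is simple in the heart.

A morphism is a \emph{ghost} if it induces zero on cohomology objects. Let $V_\psi(F)\subset\Hom^*(S,F)$ be the graded space of ghosts. It is spanned by the morphisms $S[k]\to F$ which factor through $F^\psi_{>k+1}$. We also put
\[\nu_\psi(F):=\chi(S,R_\psi(F))=-\la s,w_\psi(F)\ra.\]

\begin{lem}\label{key}
Let $\psi,\psi'$ be generic.
\begin{itemize}
\item[(1)] If $\psi\leq\psi'$, then $V_{\psi'}(F)\subset V_\psi(F)$.
\item[(2)] The space $V_{\psi+\pi}(F)$ is spanned by the morphisms $S[k]\to F$ which factor through $F^\psi_{>k+2}$, and $\dim V_\psi(F)/V_{\psi+\pi}(F)=\ext^1(S,R_\psi(F))$.
\item[(3)] If $|\psi-\psi'|\geq\pi$, then $\nu_\psi(F)+\nu_{\psi'}(F)\geq0$.
\end{itemize}
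\end{lem}
\begin{proof}
(1) We may assume $\psi'-\psi<\pi$. Then both truncations can be computed at one point $(r,\theta)$, where the phases for $\psi'$ are lower than those for $\psi$. So $F^{\psi'}_{>k}\to F$ factors through $F^\psi_{>k}$.

(2) Compute $F^{\psi+\pi}_{>k+1}$ at an angle slightly greater than $\psi+\pi/2$. We find that it is the truncation $F_{\geq k+2}$ for $\sigma(r,\psi+\pi/2,\psi)$. The cone of $F^\psi_{>k+2}\to F_{\geq k+2}$ is an extension of copies of $S[k+1]$. Since $\Ext^1(S,S)=0$, the first assertion follows. So $V_\psi/V_{\psi+\pi}$ is the middle column of the spectral sequence in Lemma \ref{ss}.

(3) By (1) and (2), we have $\ext^1(S,R_\psi(F))+\ext^1(S,R_{\psi'}(F))\leq\delta'(S,F)$. On the other hand,
\[\nu_\psi(F)=\delta'(S,R_\psi(F))-2\,\ext^1(S,R_\psi(F))\geq\delta'(S,F)-2\,\ext^1(S,R_\psi(F)).\]
Add this to the same inequality for $\psi'$.
\end{proof}

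\begin{prop}\label{convex}
The function $m_y(F)$ is convex along every geodesic of $Y$. If it is constant on a segment in $Y^\circ$, the classes of all stable factors there are orthogonal to the plane spanned by the segment. Moreover, $m_y(S_c)\geq\sqrt2\sinh d(y,c)$.
\end{prop}
\begin{proof}
Consider a unit speed segment $p$ in $Y^\circ$ with unit normal $\xi\in N_\RR$. For a class $x$, put $f=\la x,p\ra$ and $a=\la x,\xi\ra$. Then $f''=f$ and $|Z(x)|^2=f'^2+a^2$, so
\[|Z(x)|''=\frac{f'^2}{|Z(x)|}+\frac{a^2f^2}{|Z(x)|^3}.\]
This is nonnegative, and it vanishes on an interval only if $x\in\RR\xi$. For a root it is at least $|Z(x)|$, by \eqref{Z}. At a wall, the mass is $C^1$ by Lemma \ref{walls}(2), because the derivative of $|Z|$ is additive on classes of the same phase.

At a cone point, let $j$ be the number of stable factors on the ray $\theta$ which are shifts of $S$. For generic $\psi$ with $|\psi-\theta|<\pi/2$, we have
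\[\nu_\psi(F)=2j+\sqrt2\sum_{x\neq\pm s}\operatorname{sgn}\la x,e_\psi\ra\la x,c\ra.\]
Hence the outward derivative of the mass along this ray is
\[\sqrt2\,j+\sum_{x\neq\pm s}\frac{\la x,c\ra\la x,e_\theta\ra}{|Z_c(x)|}=\frac1{2\sqrt2}\int_{-\pi/2}^{\pi/2}\nu_{\theta+u}(F)\cos u\,du.\]
By Lemma \ref{key}(3), two rays with $|\theta-\theta'|\geq\pi$ have outward derivatives of nonnegative sum. This proves convexity. For $F=S_c$, all stable classes are roots, so $m''\geq m$ as distributions. Since $m=\sqrt2\sinh r$ near $c$, the last assertion follows.
\end{proof}

In particular, the cone point of a spherical object is unique: it is the only zero of its mass.

\section{Lower bound of Ext groups of spherical objects}
In this section, we prove Theorem \ref{D}. The following proposition is the main step.

\begin{prop}\label{side}
Let $(p,n)$ be a regular frame for $S_c$, and let $u$ be the unit tangent vector at $p$ of the geodesic from $p$ to $c$. If $\la n,u\ra>0$, then $S_c$ is future. If $\la n,u\ra<0$, then $S_c$ is past.
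\end{prop}
\begin{proof}
It suffices to prove the first statement. Let $\alpha\in(-\pi/2,\pi/2)$ be the angle from $u$ to $n$. At each point $q\in Y^\circ$ of the geodesic, let $n(q)$ make the angle $\alpha$ with the direction toward $c$. After a small change of $\alpha$, the resulting angles at the cone points are generic. We follow $w=w(S_c)$ as $q$ moves from $c$ to $p$. Near $c$, it is the future root $s$.

On an open segment we have $n(q)=-\cos\alpha\,q'\pm\sin\alpha\,\xi$ with $\xi$ constant. For a future root $y$, it follows that
\[\la y,n(q)\ra'=-\cos\alpha\,\la y,q\ra>0.\]
So the non-regular frames are isolated, and $w$ changes only there. Let $q_0$ be such a point. By Lemma \ref{walls}(2), the factors with nonintegral phase at $q_0$ contribute the same vector on both sides. The other factors contribute past roots just before $q_0$, and future roots just after $q_0$. Thus $w$ jumps by a future vector, and it remains future.

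Suppose that we arrive at a cone point along the ray $\theta'$ and leave along the ray $\theta$. On the first ray the direction toward $c$ is outward, and on the second it is inward. So $w$ changes from $-w_{\theta'+\alpha}(S_c)$ to $w_{\theta+\alpha}(S_c)$. The former is future, which means $\nu_{\theta'+\alpha}(S_c)<0$. Since $|\theta-\theta'|\geq\pi$, Lemma \ref{key}(3) gives $\nu_{\theta+\alpha}(S_c)>0$. By Lemma \ref{ss}, the latter vector is future as well.
\end{proof}

Theorem \ref{D} is the case $\alpha=\pi$, $t=0$ of the following.

\begin{thm}\label{product}
Let $\sigma$ be normalized and lie over $p$. Assume that the geodesics from $p$ to the cone points $c,c'$ make an angle at least $\alpha>0$. Then
\[\delta'_t(S_c,S_{c'})\geq2\eta(\alpha)^2e^{-3|t|}\,m_{\sigma,-t}(S_c)\,m_{\sigma,t}(S_{c'}).\]
\end{thm}
\begin{proof}
By Proposition \ref{side}, there is an arc of length $\alpha$ in which every regular $n$ makes $S_c$ future and $S_{c'}$ past. For such $n$, we apply Lemmas \ref{ss} and \ref{cone}(1) to the cohomology objects, and get
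\[\delta'_t(S_c,S_{c'})\geq2e^{-t}\Bigl(\sum_ie^{it}\hgt(H^iS_c)\Bigr)\Bigl(\sum_je^{-jt}\hgt(H^jS_{c'})\Bigr).\]
The stable factors which contribute to $H^j$ have phases in $(-j,1-j]$. So the last sum is at least $e^{-|t|}\sum_x|\la x,n\ra|e^{t\phi(x)}$, and similarly for the first sum with $-t$. Rotating $n$ adds a constant to the phases, which cancels in the product. Now apply Lemma \ref{avg} with $k=2$.
\end{proof}

\section{Classification of autoequivalences}
In this section, we prove Theorems \ref{A} and \ref{B}.

\subsection{Growth of objects}
\begin{prop}\label{growthG}
If $\Phi$ is not hyperbolic, then $\hcat(\Phi)=0$. If $\Phi$ is hyperbolic, then $\hcat(\Phi)\geq\ell(\Phi)$, and for each $t$ there are $C$ and $n_0$ with
\[C^{-1}e^{nh_t(\Phi)}\leq\delta'_t(G,\Phi^nG)\leq Ce^{nh_t(\Phi)}\qquad(n\geq n_0).\]
If $t=0$ and the axis meets $K$, then $C$ and $n_0$ can be chosen independently of $\Phi$.
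\end{prop}
\begin{proof}
If $\Phi$ is not hyperbolic, Lemma \ref{thick} gives a fixed point in $Y^\circ$, or arbitrarily short paths from a point $p$ to $\Phi p$ along horocycles or along circles around a cone point. On these paths $\log m(F)$ is uniformly Lipschitz, by Lemma \ref{walls}(3) and because $|Z(s)|$ is constant on a circle. So $\hcat(\Phi)=0$ by Lemma \ref{MH}.

Let $\Phi$ be hyperbolic. Proposition \ref{convex} gives $\hcat(\Phi)\geq\ell(\Phi)$. Take $p\in Y^\circ$ on the axis. Let $c_1,c_2,c_3$ be the cone points of the summands of $G$, and let $L:=\max d(p,c_i)$. If $n\ell(\Phi)\geq2L$, then by comparison the geodesic from $p$ to $\Phi^{\pm n}c_i$ makes an angle at most $\pi/6$ with the corresponding half of the axis. Put $u_n:=\delta'_t(G,\Phi^nG)$. For $a,b\geq2L/\ell(\Phi)$, Theorem \ref{product} and Lemma \ref{MH} give
\[u_{a+b}=\delta'_t(\Phi^{-a}G,\Phi^bG)\geq C^{-1}m_{\sigma,-t}(\Phi^{-a}G)\,m_{\sigma,t}(\Phi^bG)\geq C^{-1}u_au_b.\]
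By \eqref{sub}, we also have $u_{a+b}\leq Cu_au_b$. Hence $(u_n/C)^k\leq u_{kn}\leq(Cu_n)^k$, and we let $k\to\infty$. The uniformity follows from the compactness of $K$ and $\ell(\Phi)\geq\ell_0$.
\end{proof}

Let $p\in Y^\circ$ lie on the axis of $\Phi$. Since $m_p(\Phi^nF)=m_{\Phi^{-n}p}(F)$, this sequence is convex. So, as $n\to\infty$, it is bounded or it tends to infinity.

\begin{prop}\label{growthF}
Let $\Phi$ be hyperbolic. Assume that $m_p(\Phi^nF)$ and $m_p(\Phi^{-n}E)$ are unbounded for $n\geq0$. Then $\delta'(E,\Phi^nF)\asymp\lambda^n$ for $n\gg0$.
\end{prop}
\begin{proof}
The upper bound follows from \eqref{sub} and Proposition \ref{growthG}. For the lower bound, fix a spherical object $S$ and let $a,b$ be large. Apply Lemma \ref{avg} to the arc of length $\pi/2$ centered at the forward direction of the axis. We obtain a regular frame at $p$ in which each of
\[\Phi^bF,\quad\Phi^bS,\quad\Phi^{-a}E,\quad\Phi^{-a}S\]
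has height at least a fixed multiple of its mass. By Proposition \ref{side}, $\Phi^bS$ is future and $\Phi^{-a}S$ is past. The four heights tend to infinity, whereas $\delta'(\Phi^bF,\Phi^bF)$ and $\delta'(\Phi^bS,\Phi^bF)$ do not depend on $b$. So $\Phi^bF$ is future by Lemma \ref{cone}(2). Likewise $\Phi^{-a}E$ is past. Hence
\begin{equation}\label{EF}
\delta'(E,\Phi^{a+b}F)\geq C^{-1}m_p(\Phi^{-a}E)\,m_p(\Phi^bF)\qquad(a,b\gg0).
\end{equation}
Taking $E=G$ and fixing $b$, we get $m_p(\Phi^nF)\geq C^{-1}\lambda^n$. Taking $F=G$ and fixing $a$, we get $m_p(\Phi^{-n}E)\geq C^{-1}\lambda^n$. Substitute these bounds in \eqref{EF}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Part (1) is Proposition \ref{growthF} with $E=G$.

For (2), we first show that only finitely many spherical objects, up to shift, have mass below a given bound. Such an object has boundedly many stable factors, taken up to shift from a finite list. It is indecomposable, so by Serre duality its consecutive Harder--Narasimhan phases differ by at most $1$. After a shift, all these objects therefore occur in one family over a scheme of finite type. Each of them is rigid and occupies an open subset. So they are finite in number.

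Let $0<\hcat(\Phi)\leq B$. After conjugation, the axis meets $K$. By Proposition \ref{growthG}, the objects $\Phi^{n_0}\OO_X(1)$ and $\Phi^{n_0}\OO_X(2)$ have masses bounded in terms of $B$. So there are finitely many possibilities for $\Phi^{n_0}c_1$ and $\Phi^{n_0}c_2$. An element which fixes $c_1$ and $c_2$ fixes a point of $Y^\circ$ between them. Hence there are finitely many possibilities for $\Phi^{n_0}\in\Gamma$. This element determines the axis of $\Phi$ and the action of $\Phi$ on it. So it leaves finitely many choices for $\Phi$.
\end{proof}

\subsection{Bounded orbits}
\begin{prop}\label{bent}
If $\Phi$ has a bent axis, then $m_p(\Phi^nF)$ is unbounded for $n\geq0$, for every $F\neq0$.
\end{prop}
\begin{proof}
Otherwise $m_y(F)$ is convex and bounded on the backward half of the axis, so it is nonincreasing there. The function $m_p$ takes finitely many values below any bound. Hence $m_y(F)$ is constant on a ray. This ray contains a cone point whose angle $|\theta-\theta'|$ is not a multiple of $\pi$. By Proposition \ref{convex}, the stable classes on each of the two adjacent segments are multiples of its normal vector. Computing $\hgt_\theta(F)$ on the segment of angle $\theta$, we get zero. Computing it on the segment of angle $\theta'$, we get a positive number. This is a contradiction.
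\end{proof}

\begin{prop}\label{bounded}
If $\Phi$ does not have a bent axis, then $m_p(\Phi^nF)$ is bounded for $n\in\ZZ$, for some $F\neq0$.
\end{prop}
\begin{proof}
If $\Phi$ fixes a point of $Y^\circ$, any $F$ will do. If it fixes a cone point $c$, take $S_c$.

Suppose that $\Phi$ preserves a horoball, centered at a primitive isotropic vector $e$. Choose a horocycle on which $|Z(e)|=|\la e,p\ra|=\varepsilon$ is small. Let $x\neq0$ satisfy $x^2\geq-2$ and $|Z(x)|\leq\varepsilon$ at one of its points. By \eqref{Z}, we have $x^2<1$ and $|\la x,e\ra|\leq\varepsilon^2+\varepsilon\sqrt{2+\varepsilon^2}<1$. Since $e^\perp/\ZZ e$ is positive definite, $x\in\ZZ e$. So a semistable object of class $e$ stays stable along the horocycle, and has constant mass.

It remains to treat an axis whose angles are all multiples of $\pi$. Its image lies in a geodesic $\HH\cap v^\perp$ with $v^2>0$. We can take $v\in N$. Indeed, either $v^\perp$ contains two independent roots, or the axis has no cone points and $v$ spans the eigenspace of the hyperbolic isometry $\Phi^H$ with eigenvalue $\pm1$. Let $\gamma\subset Y^\circ$ be the invariant path which follows the axis and goes around its cone points on small circular arcs. Put $u:=2v$. As $|Z(u)|$ is bounded on $\gamma$, it suffices to find an object of class $u$ which is semistable along all of $\gamma$.

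We use a dimension count as in \cite{MYY}, \cite{BM}. The walls for the class $u$ are locally finite and perpendicular to $\HH\cap v^\perp$. So $\gamma$ crosses them transversally, one at a time. Suppose that an object is destabilized at a wall, with Harder--Narasimhan classes $a_1,\dots,a_k$ on the other side. Let $q$ be the point where the wall meets $v^\perp$, and write $a_i=\alpha_iu+\beta_iq$. The $Z(a_i)$ lie on the ray of $Z(u)$ at the crossing. Hence $\alpha_i\geq0$; on a circular arc, this holds because the radius is small and finitely many classes occur. As $\sum\alpha_i=1$ and $a_i\neq0,u$, the even integer
\[\la a_i,u-a_i\ra=\alpha_i(1-\alpha_i)u^2+\beta_i^2\]
is positive. We claim that it is at least $2\epsilon(a_i)$. This is clear if $a_i^2>0$. If $a_i^2=0$, it equals $2\la a_i,v\ra$, which is divisible by $2\epsilon(a_i)$. If $a_i^2<0$, it equals $\alpha_iu^2+2\epsilon(a_i)$.

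The groups $\Ext^2$ from lower to higher Harder--Narasimhan factors vanish. So the stack of objects of this type has dimension at most
\[\sum_i(a_i^2+\epsilon(a_i))+\sum_{i<j}\la a_i,a_j\ra=u^2-\sum_i\bigl(\tfrac12\la a_i,u-a_i\ra-\epsilon(a_i)\bigr)\leq u^2.\]
Take a component of dimension $u^2+1$ of the stack of semistable objects at a general point of $\gamma$. A dense open substack survives each wall. There are countably many walls, so a very general object survives all of them.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Clearly (1) implies (2). By Proposition \ref{bounded}, (2) implies (3). Applying Proposition \ref{bent} to $\Phi^{\pm1}$ and then Proposition \ref{growthF}, we see that (3) implies (4). Finally, (4) with $E=G$ implies (1), by Lemma \ref{MH}.
\end{proof}

\begin{ex}\label{exO}
Let $H=c_1(\OO_X(1))$ and $H^2=2d$. Identify $\HH$ with the upper half plane by the central charges $\la e^{\tau H},-\ra$. The region $\operatorname{Im}\tau>1/\sqrt d$ lifts to geometric stability conditions, and the cone point of $\OO_X(k)$ lies on its boundary at $k+\sqrt{-1}/\sqrt d$. The twist $T_{\OO_X}$ is the counterclockwise rotation by $\pi$ around the cone point $c$ of $\OO_X$ (cf.\ \cite[Theorem 12.1]{Bri}). For $\Phi=T_{\OO_X}\circ(-\otimes\OO_X(-1))$, the segments from $c$ to $\Phi^{\pm1}c$ therefore make the angle
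\[2\pi-2\arctan(\sqrt d/2)\in(\pi,2\pi).\]
Their translates form a bent axis. So $\Phi$ is pseudo-Anosov in every degree, including those in which its spectral radius on $N$ is $1$.
\end{ex}

\section{Asymptotic formula}
In this section, we prove Theorem \ref{C}. Let $c$ be a cone point of the axis with angle greater than $2\pi$, and use the notation of Section \ref{local}. Let $\theta_+$ and $\theta_-$ be the angles of the forward and backward halves of the axis. Since $\delta'(E,\Phi^nF)=\delta'(F,\Phi^{-n}E)$, we may replace $\Phi$ by $\Phi^{-1}$ and assume $\theta_->\theta_++2\pi$. Choose a small $\varepsilon>0$ and a generic $\psi_0$ with
\begin{equation}\label{psi0}
\theta_++\tfrac\pi2+\varepsilon\leq\psi_0,\qquad\psi_0+\pi\leq\theta_--\tfrac\pi2-\varepsilon.
\end{equation}

\begin{lem}\label{compose}
Let $\psi$ be generic. Under Serre duality, the space of ghosts in $\Hom^*(E,S)$ is the annihilator of $V_{\psi+\pi}(E)$. If graded subspaces $U\subset\Hom^*(E,S)$ and $W\subset\Hom^*(S,F)$ contain no nonzero ghost, then $U\otimes W\to\Hom^*(E,F)$ is injective.
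\end{lem}
\begin{proof}
A morphism $E\to S[k]$ is a ghost exactly when it vanishes on $E^\psi_{>k}$. The Serre dual of this restriction map is $\Hom(S[k-2],E^\psi_{>k})\to\Hom(S[k-2],E)$. So the first assertion is Lemma \ref{key}(2). For the second, pass to cohomology in the heart in which $S$ is simple. There the composition $\Hom(A,S)\otimes\Hom(S,B)\to\Hom(A,B)$ is injective for all $A$ and $B$.
\end{proof}

\begin{lem}\label{many}
There are $M,\kappa>0$ with the following property. Assume that
\[m_c(F)>M\max\{\delta'(F,F)^{1/2},\ \delta'(F,\Phi^{\pm b}S)\}\]
for some $b\geq1$ and one of the signs. Then each interval of length $\varepsilon$ in $(\theta_\pm-\frac\pi2,\theta_\pm+\frac\pi2)$ contains a generic $\psi$ with $\dim V_\psi(F)/V_{\psi+\pi}(F)\geq\kappa\,m_c(F)$.
\end{lem}
\begin{proof}
Lemmas \ref{cone} and \ref{avg} use only \eqref{ext1} and linear algebra. So they also hold at $c$, for $w_\psi$, $\hgt_\psi$ and $n=-e_\psi$. Choose $\psi$ such that $\hgt_\psi\geq\kappa m_c$ for both $F$ and $\Phi^{\pm b}S$, where $\kappa=\eta(\varepsilon)^2$. The object $\Phi^{\pm b}S$ is past, by Proposition \ref{side} at the point $(r,\theta_\pm)$. Its mass at $c$ is at least $\sqrt2\sinh\ell(\Phi)$. For large $M$, Lemma \ref{cone}(2) shows that $F$ is past, and moreover $w_\psi^\perp(F)^2\leq-\hgt_\psi(F)^2/2$. Since $\la s,e_\psi\ra=0$, the inequality \eqref{CS} gives
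\[\ext^1(S,R_\psi(F))\geq\la s,w_\psi^\perp(F)\ra\geq\hgt_\psi(F).\]
Now use Lemma \ref{key}(2).
\end{proof}

\begin{lem}\label{noghost}
For each $E\neq0$ there is $a(E)$ such that, for $a\geq a(E)$, the space $\Hom^*(\Phi^{-a}E,S)$ contains no nonzero ghost for $\psi_0$.
\end{lem}
\begin{proof}
Put $E_a:=\Phi^{-a}E$. By Theorem \ref{A} and convexity, $m_c(E_a)\to\infty$. The numbers $\delta'(E_a,E_a)$ and $\delta'(E_a,\Phi^{-a}S)$ are constant. So for large $a$, Lemma \ref{many} gives a generic $\psi>\theta_-+\pi/2-\varepsilon$ with $\dim V_\psi(E_a)>\delta'(E,E)$. By Lemma \ref{compose} at the angle $\psi-\pi$,
\[\dim V_\psi(E_a)\cdot\operatorname{codim}V_{\psi-\pi}(E_a)\leq\delta'(E,E).\]
Hence this codimension is zero. By \eqref{psi0}, we get $V_{\psi_0+\pi}(E_a)=\Hom^*(S,E_a)$, and we apply Lemma \ref{compose} again.
\end{proof}

We put
\[\|F\|:=\sup_{a\geq a(G)}\lambda^{-a}\delta'(\Phi^{-a}G,F).\]
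Then $\|\Phi F\|\leq\lambda\|F\|$. For fixed $p\in Y^\circ$ we have $\|F\|\asymp m_p(F)$, by \eqref{sub}, Lemma \ref{MH} and Proposition \ref{growthG}.

\begin{lem}\label{renew}
There are $\tau<1$ and $b_0$ with the following property. For each $b\geq b_0$ and each $F$, there are an object $F'$ and an integer $0\leq d\leq C\lambda^b\|F\|$ such that $\|F'\|\leq\tau\lambda^b\|F\|$ and
\begin{equation}\label{split}
\delta'(\Phi^{-a}E,\Phi^bF)=d\,\delta'(\Phi^{-a}E,S)+\delta'(\Phi^{-a}E,F')
\end{equation}
for all $E\neq0$ and $a\geq a(E)$. If $F=S$, we can take $d>0$.
\end{lem}
\begin{proof}
By Theorem \ref{A}, there is $0<\beta<1$ with $\|\Phi^bS\|>\beta\lambda^b\|S\|$ for all $b\geq0$. If $\|\Phi^bF\|\leq\beta\lambda^b\|F\|$, we take $d=0$ and $F'=\Phi^bF$.

Assume the opposite inequality. Fix $p\in Y^\circ$ on the axis between $c$ and $\Phi c$. By convexity on the segment from $c$ to $\Phi^bp$,
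\[m_p(\Phi^bF)\leq\max\{m_c(\Phi^bF),\ m_p(F)\}.\]
So $m_c(\Phi^bF)\geq C^{-1}\lambda^b\|F\|$ for large $b$, independently of $F$. By \eqref{sub}, we have $\delta'(F,F)\leq C\|F\|^2$ and $\delta'(F,S)\leq C\|F\|$. Thus Lemma \ref{many} applies to $\Phi^bF$ for large $b$. Use it on the interval with left end $\theta_+-\pi/2$. By \eqref{psi0}, a graded complement $W$ of $V_{\psi_0}(\Phi^bF)$ has dimension $d\geq C^{-1}\lambda^b\|F\|$.

Let $F'$ be the cone of $W\otimes S\to\Phi^bF$. By Lemmas \ref{compose} and \ref{noghost}, this morphism is injective on $\Hom^*(\Phi^{-a}E,-)$. This gives \eqref{split}. Taking $E=G$ and using $\delta'(\Phi^{-a}G,S)\geq C^{-1}\lambda^a$, we obtain
\[0\leq\|F'\|\leq\lambda^b\|F\|-C^{-1}d.\]
Both remaining bounds follow.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Fix $b\geq b_0$ and put $\lambda_1:=\tau^{1/b}\lambda<\lambda$. We iterate Lemma \ref{renew}, starting with $F_0=F$. This gives objects $F_j$ and integers $d_j\geq0$, independent of $E$, such that $\|F_j\|$ and $d_j$ are $O(\lambda_1^{jb})$. For $n=a+kb$ with $a(E)\leq a<a(E)+b$, we have
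\[\delta'(E,\Phi^nF)=\sum_{j=1}^kd_j\,\delta'(E,\Phi^{n-jb}S)+\delta'(\Phi^{-a}E,F_k).\]
The last term is $O(\lambda_1^n)$. Put
\[P_{E,F}(z):=\sum_{n\geq0}\delta'(E,\Phi^nF)z^n,\qquad D_F(z):=\sum_{j\geq1}d_jz^{jb}.\]
Then $D_F$ and $P_{E,F}-D_FP_{E,S}$ are holomorphic on $|z|<1/\lambda_1$.

Taking $F=S$, we see that $(1-D_S)P_{E,S}$ is holomorphic on this disc. By Theorem \ref{A}, the series $P_{E,S}$ converges for $|z|<1/\lambda$ and tends to infinity as $z$ increases to $1/\lambda$. So $D_S(1/\lambda)=1$. The coefficients of $D_S$ are nonnegative, and $d_1>0$. Hence $1/\lambda$ is a simple zero of $1-D_S$, and every zero on $|z|=1/\lambda$ satisfies $(\lambda z)^b=1$. We can repeat the argument with $b+1$ in place of $b$. Therefore the simple pole at $1/\lambda$ is the only pole of $P_{E,S}$ on this circle.

The zeros of $1-D_S$ are discrete. So there is $\mu<\lambda$, independent of $E$ and $F$, such that $P_{E,F}$ is meromorphic near $|z|\leq1/\mu$ and has no other pole there. The formula follows, with
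\[I^-(E):=\lim_{z\to1/\lambda}(1-\lambda z)P_{E,S}(z),\qquad I^+(F):=D_F(1/\lambda).\]
These numbers are positive for nonzero objects, by Theorem \ref{A}.
\end{proof}

\begin{ex}
Let $S=S_c$ be spherical, and let $\Psi$ be an autoequivalence such that $v(\Psi^{-1}S)$, $v(S)$ and $v(\Psi S)$ are linearly independent. Put $\Phi=T_S^k\circ\Psi$. Since $T_S$ rotates by $\pi$ around $c$, the angle at $c$ between $\Phi^{-1}c$ and $\Phi c$ is $|k|\pi+O(1)$. For $|k|\gg0$, the axis passes through these three points, whose images in $\HH$ are not collinear. So Theorem \ref{C} applies to $\Phi$.
\end{ex}

\end{document}
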